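# Universal expansion rates for solitons of critical wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study forward-global wave maps from $\mathbb R^{1+2}$ into the two-sphere whose data are constant outside a compact set. No symmetry is imposed. In degree one and below the energy $12\pi$, the size of the soliton at proper time $\tau$ is either $O(\tau^{1-c})$ or $2e^{-1}\tau e^{-\sqrt{\log\tau}}(1+o(1))$, and the second law is stable. For several solitons and antisolitons with distinct velocities, the stable law becomes $c_j\tau e^{-\sqrt{\kappa\log\tau}}$. Here $\kappa$ is the least eigenvalue of an explicit matrix of the velocities, and the $c_j$ are computed from its eigenvector. The proof combines an $H^{-1}$ bound for the tension field with an almost monotone Dirichlet quotient.

## 1. Introduction

### 1.1. Critical wave maps

A map $\phi:\mathbb R^{1+2}\to\mathbb S^2\subset\mathbb R^3$ is a *wave map* if
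$$\phi_{tt}-\Delta\phi=(|\nabla\phi|^2-|\phi_t|^2)\phi.\tag{1.1}$$
The energy $\frac12\int(|\phi_t|^2+|\nabla\phi|^2)dx$ is conserved and scale invariant. Write $\mathbb R^3=\mathbb C\times\mathbb R$, $\mathbf n=(0,1)$, and
$$\Pi(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2}.$$
The harmonic maps $\Pi(\lambda/x)$ and $\Pi(\lambda/\bar x)$ have degrees $\pm1$ and energy $4\pi$. Their images under the symmetries are the *solitons* and *antisolitons* of size $\lambda$.

Solutions of small energy are global [29], and singularities require the concentration of a harmonic map [28]. Soliton resolution holds within equivariant symmetry [12, 17]. Without symmetry, see Grinis [14] for a decomposition along a sequence of times, and [11] for blow-up near the energy $4\pi$.

These results do not determine the sizes of the solitons. For finite-time blow-up, many rates have been constructed [19, 25, 8]. The stable corotational rate of Raphaël and Rodnianski [25] is known with its constant, by Kim [18]:
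$$\lambda(t)=2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}(1+o(1)).\tag{1.2}$$

Less is known as $t\to\infty$. Côte, Kenig, Lawrie and Schlag [10] proved that a global corotational solution of degree one and energy below $12\pi$ contains one soliton, of size $o(t)$. Bejenaru, Krieger and Tataru [3] found a codimension two family of equivariant solutions whose size stays bounded above and below. Pillai [22, 23] produced sizes that behave like small powers of $t$, like powers of $\log t$, or oscillate, by choosing the radiation suitably. Hwang and Kim [16] constructed bubble towers in higher equivariance classes.

These works leave open which law is selected by localized data, and which law is stable. We address both questions without symmetry.

### 1.2. Main results

We call smooth data at $t=1$ *localized* if they equal $(\mathbf n,0)$ outside a compact subset of the unit disc. Any smooth data that are constant outside a compact set can be put in this form by the symmetries. For $s\ge0$ and $z$ in the unit disc $\mathbb D$, set
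$$u(s,z)=\phi\Big(\tau\frac{1+|z|^2}{1-|z|^2},\ \tau\frac{2z}{1-|z|^2}\Big),\qquad\tau=e^s.$$
Thus $z$ labels a velocity and $\tau$ is proper time. The support of $u(s)-\mathbf n$ is compact in $\mathbb D$. With $m=4(1-|z|^2)^{-2}$, equation (1.1) becomes
$$m(u_{ss}+u_s)=\Delta u+(|\nabla u|^2-m|u_s|^2)u.\tag{1.3}$$
Let $\|\cdot\|$ be the norm of $L^2(m\,dz)$, and put
$$E=\tfrac12\int_{\mathbb D}|\nabla u|^2,\qquad K=\|u_s\|^2,\qquad\mathcal E=E+\tfrac12K.$$
Then $\mathcal E'=-K$.

A *configuration* $q$ consists of distinct points $q_1,\dots,q_N\in\mathbb D$ with signs $\sigma_j=\pm1$. We say that $(u,u_s)$ is *$\delta$-close to $q$* if
$$\mathcal E<4\pi N+\delta,\qquad\sigma_j\int_{|z-q_j|<\delta}u\cdot(\partial_1u\times\partial_2u)>4\pi-\delta\quad\text{for all }j.$$
A global solution *converges to $q$* if, for every $\delta>0$, it is $\delta$-close to $q$ for all large $s$.

For $a_j\in\mathbb C\setminus\{0\}$, $p_j\in\mathbb D$ and $\sigma_j=1$, define
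$$Q_j=\Pi\Big(\frac{(1-|p_j|^2)a_j}{z-p_j}\Big),\qquad G_j=\frac{1-\bar p_jz}{z-p_j}-\overline{\Big(\frac{z-p_j}{1-\bar p_jz}\Big)}.$$
If $\sigma_j=-1$, conjugate $z-p_j$ in $Q_j$, and conjugate $G_j$. In its rest frame, $Q_j$ has size
$$\lambda_j=2|a_j|\tau.$$
The *interaction matrix* $M(p)$ is given, when $\sigma_j=1$, by
$$M_{jk}=(1-|p_j|^2)(1-|p_k|^2)\times\begin{cases}(1-\bar p_jp_k)^{-2}&\text{if }\sigma_k=\sigma_j,\\(\bar p_j-\bar p_k)^{-2}&\text{if }\sigma_k\ne\sigma_j,\end{cases}$$
and by the conjugate expression when $\sigma_j=-1$. It is Hermitian with unit diagonal. For $j\ne k$ we also set $\Gamma_{jk}=\frac1{4\pi}\int m\,\overline{G_j}G_k$.

**Theorem 1.1 (One soliton).** *Let $\phi$ be a forward-global wave map with localized data of degree one and energy less than $12\pi$. Then $\phi$ converges to a configuration with $N=1$, and (1.5) below holds. With an absolute constant $c>0$, either $\lambda\lesssim\tau^{1-c}$, or*
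$$\lambda=2e^{-1}\,\tau\,e^{-\sqrt{\log\tau}}\,(1+o(1)).\tag{1.4}$$
*Among these data, those giving a global solution that satisfies (1.4) form a nonempty open set.*

Openness always refers to the $C^\infty$ topology on data that equal $(\mathbf n,0)$ outside a fixed compact subset of the unit disc.

**Theorem 1.2 (Several solitons).** *Let $M(q)$ be positive definite. There are $\delta_1,c>0$ with the following property. Let $\phi$ be forward-global, with localized data, and $\delta_1$-close to $q$ at one time $s_0$. Then $\phi$ converges to a configuration $p^\infty$, and there are parameters $a_j(s)$, $p_j(s)$ and $R_j(s)\in SO(3)$ with*
$$\Big\|\nabla\Big(u-\sum_jR_jQ_j\Big)\Big\|_{L^2(\mathbb D)}+\|u_s\|+|a|+|p-p^\infty|\to0.\tag{1.5}$$
*One of the following holds.*

- *(Exceptional regime) $\max_j\lambda_j\lesssim\tau^{1-c}$.*
- *(Expanding regime) $\max_j\lambda_j=\tau\exp\big(-(1+o(1))\sqrt{\kappa\log\tau}\big)$, where $\kappa$ is an eigenvalue of a principal submatrix of $M(p^\infty)$.*

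*In the expanding regime, suppose that the ratios $\lambda_j/\lambda_k$ stay bounded. Then $\kappa$ is an eigenvalue of $M(p^\infty)$. If it is simple, with unit eigenvector $v$, then*
$$\lambda_j=2|v_j|\,e^{(c_*-1-\kappa)/2}\;\tau\,e^{-\sqrt{\kappa\log\tau}}\,(1+o(1)),\tag{1.6}$$
*where*
$$c_*=-\sum_j|v_j|^2\log|v_j|^2+\sum_{j\ne k}\Gamma_{jk}(p^\infty)\,\bar v_jv_k.$$

Call $q$ *regular* if $M(q)$ is positive definite, its least eigenvalue is simple, and the corresponding eigenvector has no zero entry.

**Theorem 1.3 (Stability of the law).** *Consider the localized data whose solutions are global, converge to a regular configuration, and satisfy (1.6) with the least eigenvalue. This set is open. The limits $p^\infty$ that occur are dense among regular configurations.*

**Remark 1.4 (Equal signs).** If all signs agree, $M$ is a Gram matrix of Bergman kernels, hence positive definite. For the vertices of a small centred regular polygon it is circulant, with simple eigenvalues and eigenvectors without zero entries. By real analyticity, regular configurations are dense for every $N$.

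**Remark 1.5 (Pairs).** Let $N=2$, and let $\gamma$ be the relative Lorentz factor. The least eigenvalue is
$$\kappa=\frac{\gamma-1}{\gamma+1}\ \text{ for equal signs},\qquad\kappa=\frac{\gamma-3}{\gamma-1}\ \text{ for opposite signs}.$$
Thus soliton–antisoliton pairs with $\gamma>3$ arise from open sets of degree zero data. The value $3$ is sharp in the following sense. For $\gamma<3$ there are data arbitrarily close to the pair with $\mathcal E<8\pi$ (Section 5.1), and these cannot converge to any pair.

**Remark 1.6 (Scope).** Theorems 1.1 and 1.2 assume global existence, while Theorem 1.3 proves it. We do not describe the exceptional regime further, and we do not prove that it is non-generic.

### 1.3. Strategy of the proof

*1. Reduction to a static problem.* The monotonicity of $\mathcal E$ is known [30, 28, 14], as is the conservation law for $u\times\nabla u$ [27]. We show that the dissipation $K$ controls the tension field in $L^2_sH^{-1}$. This removes the need for any estimate of the remainder above the energy level.

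*2. Static expansions.* We expand the energy and $I=\frac12\|u-\mathbf n\|^2$ with errors measured by the tension. The tools are Wente's inequality and the rigidity theorem of [5]. Related matrices built from Green's functions govern bubbling for $H$-systems [7] and for the critical heat equation [9].

*3. A Dirichlet quotient.* The quantity $I$ satisfies an exact virial identity. It implies that a logarithmically corrected quotient of the excess energy by $I$ is almost monotone, in the spirit of [2, 13]. Its limit is $\kappa$.

*4. Integration.* We integrate the virial identity to second order. As in [18], the constant is read from an identity on the whole section of the light cone, so that no cutoff error enters. The analogous $e^{-2\sqrt t}$ law for the equivariant harmonic map heat flow on a disc appears in [4, 1].

### 1.4. Organization of the paper

Section 2 proves the tension estimate and Section 3 the static expansions. Theorem 1.2 is proved in Section 4, and Theorems 1.3 and 1.1 in Section 5.

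### 1.5. Notation and quoted results

A *solution* is a smooth solution of (1.3) with $u-\mathbf n$ compactly supported in $\mathbb D$, locally uniformly in $s$. We write $\|\cdot\|_2$ for the Euclidean $L^2$ norm. The operator $A=-m^{-1}\Delta$ satisfies $A\ge\frac14$ on $L^2(m\,dz)$, with form domain $H^1_0(\mathbb D)$. We set $\nabla^\perp=(-\partial_2,\partial_1)$, $u_3=u\cdot\mathbf n$, and
$$J=u\times\nabla u,\qquad T=\sup\Big\{\int J\cdot\nabla\psi:\ \psi\in H^1_0(\mathbb D),\ \|\nabla\psi\|_2\le1\Big\},$$
$$\Omega(f,g)=\partial_1f\times\partial_2g+\partial_1g\times\partial_2f,\qquad\Omega=\Omega(u,u),\qquad\mathcal V(f,g,h)=\int f\cdot\Omega(g,h).$$
Note that $\Omega=(u\cdot\Omega)u$. The field $B=J+\nabla^\perp u$ satisfies
$$\begin{gathered}B_2=-u\times B_1,\qquad|B_1|^2=|\nabla u|^2-u\cdot\Omega,\\ \operatorname{div}B=\operatorname{div}J,\qquad\operatorname{curl}B=\Delta u+\Omega.\end{gathered}\tag{1.7}$$

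We use four known results.

- **(W)** [32, 6] On a smooth bounded domain, suppose that one of $f,g,h$ lies in $H^1_0$. Then $\mathcal V$ is symmetric and $|\mathcal V(f,g,h)|\lesssim\|\nabla f\|_2\|\nabla g\|_2\|\nabla h\|_2$. The solution $W\in H^1_0$ of $-\Delta W=\Omega(f,f)$ obeys $\|W\|_\infty\lesssim\|\nabla f\|_2^2$. For bounded $f\in H_0^1$, $|\int f\cdot(\partial_1f\times\partial_2f)|\le(32\pi)^{-1/2}\|\nabla f\|_2^3$.
- **(R)** [5], see also [31]. If $v:\mathbb R^2\to\mathbb S^2$ has finite energy and degree $1$, there is $\omega=R\,\Pi(b/(z-p))$, with $R\in SO(3)$, such that $\|\nabla(v-\omega)\|_2^2\lesssim E(v)-4\pi$. The same holds in degree $-1$ with $\overline{z-p}$.
- **(L)** [15, 24, 20] A weakly harmonic map into $\mathbb S^2$ belonging to $\mathbf n+H^1_0(\mathbb D)$ is constant.
- **(S)** [29] Smooth data of small energy for (1.1) give global smooth solutions.

## 2. The tension estimate

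In this section we bound $T$ by the dissipation. The freedom to subtract time-independent fields will be needed for the sharp constant.

**Proposition 2.1 (Tension estimate).** *Let $u$ be a solution on an interval $\mathcal I$ of length one, with $E\le E_0$. For any time-independent $V,V'\in L^2(m\,dz)$,*
$$\int_{\mathcal I}T^2\lesssim_{E_0}\int_{\mathcal I}\big(\|u_s-V\|^2+\|u\times u_s-V'\|^2\big)+\|A^{-1/2}V'\|^2.\tag{2.1}$$
*In particular, $\int_{\mathcal I}T^2\lesssim_{E_0}\int_{\mathcal I}K$.*

*Proof.* Put $J_0=u\times u_s$ and $F=m^{-1}\operatorname{div}J$. By (1.3), $F=(\partial_s+1)J_0$. Let $P_n=\mathbf 1_{[4^{n-1},4^n)}(A)$ for $n\geq0$, so that $T^2=\sum_n\|A^{-1/2}P_nF\|^2$.

**Step 1.** Third differences.

If $\psi=P_n\psi$, Agmon's inequality on the hyperbolic plane gives
$$\sup m^{-1/2}|\nabla\psi|+\|A\psi\|\lesssim2^n\|\nabla\psi\|_2.$$
Let $\delta_hf(s)=f(s+h)-f(s)$. Then
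$$\delta_h^3J(s)=\sum_{i=0}^3\binom3i\,\delta_h^iu(s)\times\nabla\delta_h^{3-i}u(s+ih).$$
Write a term as $f\times\nabla g$. If $i\ge2$, its pairing with $\nabla\psi$ is $O(2^n\|f\|\|\nabla\psi\|_2)$. If $i\le1$, use $f\times\nabla g=\nabla(f\times g)-\nabla f\times g$ and $|f|\le2$. The pairing is then $O(2^n\|g\|\|\nabla\psi\|_2)$. In both cases the factor measured in $L^2$ is a difference of order at least two. Hence
$$\|A^{-1/2}P_n\delta_h^3F(s)\|\lesssim2^n\big(\|\delta_h^2u(s)\|+\|\delta_h^2u(s+h)\|\big).\tag{2.2}$$

**Step 2.** Averaging.

Let $s$ lie in the first half of $\mathcal I$. For the second half, reverse the sign of $h$. Fix $\varphi\in C_c^\infty(\frac1{12},\frac16)$ with integral one, and put $\varphi_n(h)=2^n\varphi(2^nh)$. Apply $A^{-1/2}P_n$ to
$$F(s)=-\delta_h^3F(s)+3F(s+h)-3F(s+2h)+F(s+3h),$$
and integrate against $\varphi_n(h)\,dh$.

By (2.2), the first term contributes to $\int T^2$ at most a constant times
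$$\iint h^{-3}\|\delta_h^2u(s)\|^2\,ds\,dh,$$
taken over $s,s+2h\in\mathcal I$. Since $\delta_h^2u=\delta_h^2(u-sV)$, Plancherel's theorem bounds this by $C\int_{\mathcal I}\|u_s-V\|^2$. Here $u_s-V$ is extended by zero outside $\mathcal I$.

In the other terms, write $F=\partial_s(J_0-V')+J_0$ and integrate by parts in $h$. The factor $\|\varphi_n'\|_{L^1}\sim2^n$ is compensated by $A^{-1/2}P_n$. By Minkowski's inequality, these terms contribute at most
$$C\sum_n\int_{\mathcal I}\big(\|P_n(J_0-V')\|^2+\|A^{-1/2}P_nJ_0\|^2\big).$$
This proves (2.1). ∎

## 3. Maps close to a configuration

This section is static. Fix a configuration $q$; implicit constants may depend on it. Let $D_j(r)$ be the Euclidean disc of radius $r$ about $q_j$. Choose $r_0$ so that the closures of the $D_j(5r_0)$ are disjoint and lie in $\mathbb D$. Set $\mathcal O=\mathbb D\setminus\bigcup_j\overline{D_j(r_0)}$ and
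$$\mathcal D^2=\int_{\mathcal O}|\nabla u|^2+\sum_j\int_{D_j(2r_0)}(|\nabla u|^2-\sigma_ju\cdot\Omega).$$
If $(u,0)$ is $\delta$-close to $q$, then $\mathcal D^2\lesssim\delta$.

Let $\mathcal Pf$ denote $f$ minus the harmonic extension of $f|_{\partial\mathbb D}$, and define
$$U=\mathbf n+\sum_j\mathcal P(Q_j-\mathbf n),\qquad w=\sum_ja_jG_j.$$
Since $G_j$ is $\mathcal P$ applied to its own polar part, for small $|a|$ we have
$$\begin{gathered}U-\mathbf n=2w+O\big(|a|^2\operatorname{dist}(z,\{p_j\})^{-2}\big),\\ \nabla U=2\nabla w+O(|a|^2)\quad\text{on }\mathcal O.\end{gathered}\tag{3.1}$$
Finally, put
$$I=\int m(1-u_3)=\tfrac12\|u-\mathbf n\|^2,\qquad S=\int m(1-u_3)^2.$$

**Proposition 3.1 (Static expansions).** *Let $u$ be smooth, with $u-\mathbf n$ compactly supported, and let $(u,0)$ be $\delta$-close to $q$ with $\delta$ small. There are parameters $a_j\neq0$, $p_j$, $R_j$, with $|p-q|\lesssim\delta$, such that the following hold with $\epsilon=T+\mathcal D^{3/2}$.*

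- *(Parameters)*
$$\Big\|\nabla\Big(u-\sum_j R_jQ_j\Big)\Big\|_2\lesssim\mathcal D,\qquad\mathcal D\sim|a|+T.\tag{3.2}$$
- *(Profile)*
$$\|u-U\|+\|\nabla(u-U)\|_{L^2(\mathcal O)}\lesssim\epsilon.\tag{3.3}$$
- *(Energy)*
$$\tfrac14T^2-C\mathcal D^{5/2}\le E-4\pi N-8\pi\,a^*M(p)a\le CT^2+C\mathcal D^{5/2}.\tag{3.4}$$
- *(Moments)*
$$\frac I{8\pi}=\sum_j|a_j|^2\log|a_j|^{-2}+\sum_{j\ne k}\Gamma_{jk}\bar a_ja_k+O(\epsilon\mathcal D|\log\mathcal D|^{1/2}),\tag{3.5}$$
$$S=16\pi|a|^2+O(\mathcal D^{5/2}),\qquad\|A^{-1/2}(u-\mathbf n)\|\lesssim\mathcal D.\tag{3.6}$$
*For $\psi$ in a bounded subset of $C^1_c(D_j(2r_0))$,*
$$\int m\psi(1-u_3)=8\pi\psi(p_j)|a_j|^2\log|a_j|^{-2}+O(\mathcal D^2+\epsilon\mathcal D|\log\mathcal D|^{1/2}).\tag{3.7}$$
- *(Virial term)*
$$\int|\nabla u|^2(1-u_3)=8\pi N+O(\epsilon^2).\tag{3.8}$$

*Proof.* **Step 1.** Extraction of the solitons.

By Poincaré's inequality, $\|u-\mathbf n\|_{H^1(\mathcal O)}\lesssim\mathcal D$. The same bound holds in $H^1$ of some circle $\partial D_j(\rho_j)$ with $2r_0<\rho_j<3r_0$. Define $u_j:\mathbb R^2\to\mathbb S^2$ to be $u$ inside this circle and $\mathbf n$ outside $D_j(4r_0)$, interpolating radially in the chart $\Pi^{-1}$. In the interpolation region, $u_j-\mathbf n$ is $O(\mathcal D)$ in $H^1\cap L^\infty$.

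The map $u_j$ has degree $\sigma_j$ and energy $4\pi+O(\mathcal D^2)$. By (R), there is $\omega_j=R_jQ_j$ with
$$\|\nabla(u_j-\omega_j)\|_2\lesssim\mathcal D.\tag{3.9}$$
This is the only property of the parameters that we use. Comparing energies outside $D_j(\delta)$ and outside $D_j(r_0)$ gives $|p_j-q_j|\lesssim\delta$ and $|a_j|\lesssim\mathcal D$. The first bound in (3.2) follows.

Put $b_j=(1-|p_j|^2)a_j$, $\tilde\omega_j=R_j(Q_j-\mathbf n)$ and $f_j=u_j-\mathbf n-\tilde\omega_j$. Then
$$|\tilde\omega_j|\lesssim\frac{|b_j|}{|b_j|+|z-p_j|},\qquad\|f_j\|_{H^1(\mathbb D)}\lesssim\mathcal D.$$
Consequently
$$u-\mathbf n=\sum_j\mathbf 1_{D_j(5r_0)}\tilde\omega_j+O(\mathcal D)\quad\text{in }L^2(m\,dz)\cap L^4(m\,dz).$$
Both bounds in (3.6) follow by direct integration, the second because $\|\tilde\omega_j\|_{L^{3/2}(\mathbb D)}\lesssim|b_j|$.

By changing the phase of $a_j$, we arrange $|R_j-\mathrm{Id}|\lesssim|c|$, where $c=\mathbf n-R_j\mathbf n$. From $|\omega_j+c+f_j|=1$ we get $\big|2c\cdot\omega_j+|c|^2\big|\lesssim|f_j|$. On the disc $|z-p_j|<|b_j|$, the map $\omega_j$ covers a hemisphere with bounded distortion, and the quadratic mean of $f_j$ is $O(\mathcal D|\log|b_j||^{1/2})$. Hence
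$$|R_j-\mathrm{Id}|\lesssim\mathcal D\,\big|\log|b_j|\big|^{1/2}.\tag{3.10}$$

**Step 2.** The Jacobians.

Let $\Omega_j=\Omega(u_j,u_j)$. Then $\int\Omega_j=0$ and $\int u_j\cdot\Omega_j=8\pi\sigma_j$. Define $W_j\in H^1_0(\mathbb D)$ by $-\Delta W_j=\sigma_j\Omega_j$, and put $W=\sum W_j$.

Since $-\Delta\omega_j=\sigma_j\Omega(\omega_j,\omega_j)$, for $\psi\in H^1_0(\mathbb D)$ we have
$$\int\psi\cdot(\Omega_j+\sigma_j\Delta\omega_j)=2\mathcal V(\tilde\omega_j,f_j,\psi)+\mathcal V(f_j,f_j,\psi).$$
By (W) and $\|\tilde\omega_j\|_{L^{8/3}}\lesssim\mathcal D^{3/4}$, the right side is bounded by
$$C\mathcal D^{7/4}\big(\|\nabla\psi\|_2+\|\nabla\psi\|_{L^8(D_j(r_0/2))}\big).\tag{3.11}$$
We take $\psi=A^{-1}g$ with $g\in L^2(m\,dz)$, and then $\psi\in H_0^1$ with $\Delta\psi=\operatorname{div}F$, where $F\in L^2$ is supported in $\mathcal O$. Interior elliptic estimates and duality bound $W_j-\mathcal P\tilde\omega_j$. By (3.10), we may then remove the rotations, and we obtain
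$$\|\mathbf n+W-U\|+\|\nabla(W-U)\|_{L^2(\mathcal O)}\lesssim\mathcal D^{7/4}.\tag{3.12}$$

Write $\partial^{(j)}=\partial_z$ if $\sigma_j=1$, and $\partial^{(j)}=\partial_{\bar z}$ otherwise. For $\sigma_j=1$ we have $\tilde\omega_j=2b_j/(z-p_j)+O(\mathcal D^{7/4})$ in $L^1(\mathbb D)$, and similarly for $\sigma_j=-1$. Hence (3.11) also gives, for real $\psi\in C^2(\overline{D_j(5r_0)})$,
$$\sigma_j\int\psi\,\Omega_j=\big(8\pi b_j\,\partial^{(j)}\psi(p_j),\,0\big)+O(\mathcal D^{7/4}\|\psi\|_{C^2}).\tag{3.13}$$

**Step 3.** Control by the tension.

Let $\xi=u-\mathbf n-W\in H_0^1(\mathbb D)$. We claim that
$$\|\nabla\xi\|_2\lesssim\epsilon.\tag{3.14}$$
By a partition of unity, it suffices to bound $\Delta\xi$ in $H^{-1}(\mathcal O)$ and in each $H^{-1}(D_j(2r_0))$. The same partition and (1.7) show that $T\lesssim\mathcal D$.

Decompose $J=\nabla\alpha+\nabla^\perp\vartheta$ orthogonally, with $\alpha\in H^1_0(\mathbb D)$. Then $\|\nabla\alpha\|_2=T$ and $\|\nabla\vartheta\|_{L^2(\mathcal O)}\lesssim\mathcal D$. Let $\psi\in H^1_0(\mathcal O)$. Since $\nabla u=J\times u$, (W) on $\mathcal O$ gives
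$$\Big|\int\nabla u\cdot\nabla\psi\Big|\le T\|\nabla\psi\|_2+|\mathcal V(u,\vartheta,\psi)|\lesssim(T+\mathcal D^2)\|\nabla\psi\|_2.$$
Also $|\int\psi\cdot\Omega_j|\lesssim\mathcal D^2\|\nabla\psi\|_2$. This settles $\mathcal O$.

On $D=D_j(2r_0)$ we may assume $\sigma_j=1$, by reflection. Decompose orthogonally
$$B=\nabla\alpha_j+\nabla^\perp\xi_j+\nabla^\perp\eta_j,\qquad\alpha_j,\xi_j\in H^1_0(D),\quad\Delta\eta_j=0.$$
By (1.7), $\|\nabla\alpha_j\|_2\le T$, $\|\nabla\eta_j\|_2\lesssim\mathcal D$, and $\Delta\xi_j=\Delta\xi$ on $D$. Inserting $B_1=u\times B_2$ and $B_2=-u\times B_1$ into $\|\nabla\xi_j\|_2^2=\int B\cdot\nabla^\perp\xi_j$ gives
$$\|\nabla\xi_j\|_2^2=-\mathcal V(u,\xi_j,\xi_j)-\mathcal V(u,\eta_j,\xi_j)+O(T\|\nabla\xi_j\|_2).$$
Substitute $u=\mathbf n+\tilde\omega_j+f_j$. Constants contribute nothing, and $f_j$ contributes $O(\mathcal D^2\|\nabla\xi_j\|_2)$ by (W). Lemma A.1 gives $-\mathcal V(\omega_j,\xi_j,\xi_j)\le\frac12\|\nabla\xi_j\|_2^2$. Interior estimates for $\eta_j$ give $\|\,|\tilde\omega_j|\nabla\eta_j\|_2\lesssim\mathcal D^{3/2}$. Therefore
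$$\|\nabla\xi_j\|_2\lesssim\epsilon,\qquad\|B-\nabla^\perp\eta_j\|_{L^2(D)}\lesssim\epsilon.\tag{3.15}$$
This proves (3.14), and (3.3) follows from (3.12).

By (3.1) and (3.3), $\|\nabla u\|_{L^2(\mathcal O)}\lesssim|a|+\epsilon$. As $|\nabla\eta_j|^2$ is subharmonic, its integral over $D$ is controlled by its integral over $D\cap\mathcal O$. With (3.15), we get $\mathcal D\lesssim|a|+\epsilon$. This completes (3.2).

**Step 4.** The energy.

By (W) on $\mathcal O$, after a cutoff, $\int(u-u_j)\cdot\Omega_j=O(\mathcal D^3)$. Thus $\int\nabla u\cdot\nabla W=8\pi N+O(\mathcal D^3)$. Expand $\|\nabla\xi\|_2^2$ and use $2E=T^2+\|\nabla\vartheta\|_2^2$. This gives
$$4(E-4\pi N)=T^2+\|\nabla\xi\|_2^2+\|\nabla\vartheta\|_2^2-\|\nabla W\|_2^2+O(\mathcal D^3).\tag{3.16}$$

The function $\vartheta$ solves $\Delta\vartheta=\Omega$ with Neumann condition. Let $\vartheta^0$ solve the same problem with $\sum\Omega_j$ in place of $\Omega$. With $\Sigma=\sum(u_j-\mathbf n)$,
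$$\Omega-\sum_j\Omega_j=\Omega(u-\mathbf n-\Sigma,\ u+\Sigma),\qquad u-\mathbf n-\Sigma\in H^1_0(\mathcal O).$$
So this difference pairs with any $\psi\in H^1(\mathbb D)$ to $O(\mathcal D^2\|\nabla\psi\|_{L^2(\mathcal O)})$. It follows first that $\|\nabla(\vartheta-\vartheta^0)\|_2\lesssim\mathcal D^2$, and then that $\|\nabla\vartheta\|_2^2=\|\nabla\vartheta^0\|_2^2+O(\mathcal D^3)$.

The Neumann and Dirichlet Green's functions of the disc now give
$$\|\nabla\vartheta^0\|_2^2-\|\nabla W\|_2^2=\sum_{j,k}\iint\mathcal K_{jk}(z,z')\,\sigma_j\Omega_j(z)\cdot\sigma_k\Omega_k(z'),$$
where
$$\mathcal K_{jk}=\begin{cases}-\frac1\pi\log|1-z\bar z'|&\text{if }\sigma_j=\sigma_k,\\ \ \ \frac1\pi\log|z-z'|&\text{if }\sigma_j\ne\sigma_k.\end{cases}$$
These kernels are smooth on $\overline{D_j(5r_0)}\times\overline{D_k(5r_0)}$. Applying (3.13) in each variable, the sum equals
$$64\pi^2\sum_{j,k}\operatorname{Re}\Big(\bar b_jb_k\,\overline{\partial^{(j)}_z}\,\partial^{(k)}_{z'}\mathcal K_{jk}(p_j,p_k)\Big)+O(\mathcal D^{11/4})=32\pi\,a^*Ma+O(\mathcal D^{11/4}).$$
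Together with (3.14) and (3.16), this proves (3.4).

**Step 5.** The moments and the virial term.

By (3.3), we may replace $u$ by $U$ in $\frac12|u-\mathbf n|^2$, within the errors allowed in (3.5) and (3.7). Let $\zeta=(z-p_j)/(1-\bar p_jz)$. Then $m|G_j|^2dz=4|\zeta|^{-2}d\zeta$ and
$$|Q_j-\mathbf n|^2=\frac{4|b_j|^2}{|z-p_j|^2+|b_j|^2}.$$
Splitting the integral at $|\zeta|=|a_j|^{1/2}$ gives
$$\tfrac12\|\mathcal P(Q_j-\mathbf n)\|^2=8\pi|a_j|^2\log|a_j|^{-2}+O(|a_j|^{5/2}).$$
The cross terms give the $\Gamma_{jk}$, with error $O(\mathcal D^{5/2})$. This proves (3.5). Since $U=Q_j+O(\mathcal D)$ on $D_j(2r_0)$, (3.7) follows as well.

Finally, $\sigma_j\int(u_j\cdot\Omega_j)(1-u_j\cdot\mathbf n)=8\pi$. So the error in (3.8) is at most a constant times
$$\sum_j\int_{D_j(r_0)}(|\nabla u|^2-\sigma_ju\cdot\Omega)|u-\mathbf n|^2+\int_{\mathcal O}|\nabla u|^2|u-\mathbf n|^2+\mathcal D^4.$$
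On $D_j(r_0)$, the field $B$ is the sum of a term that is $O(\mathcal D)$ in $L^\infty$ and a term that is $O(\epsilon)$ in $L^2$, by (3.15). The same holds for $\nabla u$ on $\mathcal O$, by (3.3). The error is therefore $O(\epsilon^2+\mathcal D^2I)=O(\epsilon^2)$. ∎

## 4. Dynamics near a configuration

In this section we prove Theorem 1.2. Assume that $M(q)$ is positive definite, and that the solution is $\delta$-close to $q$ on $[s_0,s_1)$. Choose the parameters of Proposition 3.1 measurably in $s$. Define
$$X=\mathcal E-4\pi N,\qquad\ell=\log\frac1X,\qquad\mu=\frac{X\ell}I.$$
By (3.2) and (3.4), $X\sim|a|^2+T^2+K>0$. Also $\ell'=K/X\le2$, and $\ell$ is large when $\delta$ is small. By (3.5),
$$I=8\pi|a|^2\ell+O(X+T\sqrt{X\ell}),\qquad\frac1\mu=\frac{8\pi|a|^2}X+O(\ell^{-1/2}).\tag{4.1}$$
In particular $\mu\gtrsim1$.

Take the inner product of (1.3) with $\mathbf n$, integrate, and use (3.8). This gives the *virial identity*
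$$\begin{gathered}I''+I'=2K-2X+r,\\|r|\lesssim T^2+X^{3/2}+\int m|u_s|^2(1-u_3).\end{gathered}\tag{4.2}$$

### 4.1. The Dirichlet quotient

The field $Z=u_3u-\mathbf n$ generates the dilation $w\mapsto cw$ of the target. It satisfies $\langle u_s,Z\rangle=I'$ and $\|Z\|^2=2I-S$. We compare $u_s$ with a multiple of $Z$ by setting
$$\beta=\frac XI,\qquad h=u_s+\beta Z,\qquad\theta=\frac{\|h\|}{\sqrt X},\qquad\Psi=\log\mu+\frac{I'}I.$$

**Proposition 4.1 (Almost monotonicity).** *Fix $\mu_0$, and let $\delta$ be small depending on $\mu_0$. If $\mu(s_*)\le\mu_0$, then*
$$\mu(s)\le\mu(s_*)+C\ell(s_*)^{-1/2}\quad\text{on }[s_*,s_1),\qquad\int_{s_*}^{s_1}\theta^2\lesssim1.\tag{4.3}$$
*If $s_1=\infty$, then $\mu$ converges to a limit $\kappa>0$.*

*Proof.* We work on the maximal interval starting at $s_*$ on which $\mu\le2\mu_0$. There
$$|a|^2\sim X,\qquad I\sim X\ell,\qquad\beta\sim\ell^{-1},\qquad\theta\lesssim1,\qquad|I'/I|\lesssim\ell^{-1/2}.$$
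Thus $I$, $X$ and $\ell$ change by bounded factors over unit intervals. Since $X\ell$ is nonincreasing, the first bound in (4.3) holds for $s\le s_*+1$.

**Step 1.** First-order expansions.

By (3.6) and (4.1), $S/I=2/\ell+O(\ell^{-3/2})$. Substituting $u_s=h-\beta Z$ gives
$$\begin{aligned}K/X&=2\beta+O(\ell^{-2}+\theta\ell^{-1/2}+\theta^2),\\ I'/I&=-2\beta+O(\ell^{-2}+\theta\ell^{-1/2}).\end{aligned}\tag{4.4}$$
In particular,
$$\ell^{-1}\lesssim\ell'+\theta^2.\tag{4.5}$$
Since $|Z|^2\le2(1-u_3)$, the remainder in (4.2) satisfies
$$|r|\lesssim T^2+X(\theta^2+\ell^{-2}).\tag{4.6}$$

**Step 2.** The improved tension bound.

We claim that on every unit interval $\mathcal I$,
$$\int_{\mathcal I}\frac{T^2}X\lesssim\int_{\mathcal I}(\theta^2+\ell^{-2}).\tag{4.7}$$
Let a bar denote the value at a fixed time of $\mathcal I$. Apply (2.1) with $V=-\bar\beta\bar Z$ and $V'=\bar\beta\,\bar u\times\mathbf n$. Note that $u\times u_s=u\times h+\beta\,u\times\mathbf n$.

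We have $\|Z-\bar Z\|\lesssim\|u-\bar u\|\lesssim\sqrt X$. By (4.4), $|\beta-\bar\beta|\lesssim\ell^{-1}(\ell^{-1/2}+\int_{\mathcal I}\theta)$. Hence
$$\|u_s-V\|+\|u\times u_s-V'\|\lesssim\sqrt X\Big(\theta+\ell^{-1}+\int_{\mathcal I}\theta\Big).$$
By (3.6), $\|A^{-1/2}V'\|\lesssim\sqrt X/\ell$. This proves (4.7).

**Step 3.** The derivative of $\Psi$.

Expanding $\|h\|^2$ gives
$$\theta^2=\frac KX+\frac{2I'}I+\frac{2X}I-\frac{\beta S}I.$$
Eliminating $2X/I$ by (4.2), we obtain the exact identity
$$\Psi'+\theta^2=\Big(\frac K{X\ell}-\frac{\beta S}I\Big)+\Big(\frac{2K}I-\Big(\frac{I'}I\Big)^2\Big)+\frac rI.$$
By Step 1, the leading terms cancel in each bracket. They are $2\beta/\ell$ in the first and $4\beta^2$ in the second. What remains is
$$|\Psi'+\theta^2|\lesssim\ell^{-5/2}+\ell^{-1/2}\theta^2+\frac{T^2}{X\ell}.\tag{4.8}$$
Let $s\ge s_*+1$. By (4.7) and (4.5), the integral of the right side over $[s_*,s]$ is at most $C\ell(s_*)^{-1/2}(1+\int_{s_*}^s\theta^2)$. Therefore
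$$\Psi(s)+\tfrac12\int_{s_*}^s\theta^2\le\Psi(s_*)+C\ell(s_*)^{-1/2}.$$
Since $\Psi=\log\mu+O(\ell^{-1/2})$ and $\mu\gtrsim1$, this closes the bootstrap and proves (4.3).

If $s_1=\infty$, then $\Psi'$ is integrable by (4.8), and $\ell\to\infty$ by (4.5). So $\mu$ converges. ∎

### 4.2. Confinement and the dichotomy

We now fix $\mu_0$ large. If $\mu\ge\mu_0$, then (4.1) shows that $|a|^2$ is a small fraction of $X$, so $X\lesssim T^2+K$. On a unit interval where this holds, Proposition 2.1 gives
$$X(s+1)\le\int_s^{s+1}X\lesssim X(s)-X(s+1).$$
Thus **$X$ decays exponentially until the first time $s_*$ at which $\mu\le\mu_0$, and Proposition 4.1 applies from then on.**

After $s_*$, (4.5) gives $\sqrt K\le\sqrt X(\ell\ell'+\ell^{-1})\lesssim\sqrt X(\ell\ell'+\theta^2)$. Combining the two periods, for every $s\in[s_0,s_1)$,
$$\int_s^{s_1}\sqrt K\lesssim X(s)^{1/4}.\tag{4.9}$$

Let $\chi_j\in C_c^\infty(D_j(2r_0))$ equal one on $D_j(r_0)$. The density $\mathsf e=\frac12(|\nabla u|^2+m|u_s|^2)$ satisfies $\partial_s\mathsf e=\operatorname{div}(u_s\cdot\nabla u)-m|u_s|^2$. By (3.2), $\int\chi_jz\,\mathsf e=4\pi p_j+O(\sqrt X)$. Hence, for $s<s'$,
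$$|p(s')-p(s)|\lesssim\sqrt{X(s)}+\int_s^{s'}\sqrt K\lesssim X(s)^{1/4}.\tag{4.10}$$

Suppose now that the solution is $\delta_1$-close to $q$ at $s_0$, with $\delta_1\ll\delta$. As long as it is $\delta$-close, we have $X<\delta_1$ and $|p-q|\lesssim\delta_1^{1/4}$. Then (3.2) gives
$$\sigma_j\int_{D_j(\delta)}u\cdot(\partial_1u\times\partial_2u)\ge4\pi-C\sqrt X-CX\delta^{-2}>4\pi-\delta/2.$$
So the solution stays $\delta$-close as long as it exists.

Let the solution be global. Then $X\to0$ in both cases. By (4.10), $p=p^\infty+O(X^{1/4})$. This gives (1.5) and, by the last computation, convergence to $p^\infty$. If $s_*$ does not exist, then $|a|\lesssim\sqrt X\lesssim e^{-cs}$, which is the exceptional regime.

For the rest of this section we assume that $s_*$ exists. By (4.4) and $\beta\ell=\mu$,
$$(\ell^2)'=4\mu+O(\ell^{-1}+\theta\ell^{1/2}+\ell\theta^2).$$
Since $\theta^2$ is integrable and $\ell$ increases to infinity, $\int^s\ell\theta^2=o(\ell(s))$. We conclude, using also (4.7), that
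$$\ell=(2+o(1))\sqrt{\kappa s},\qquad\int^s\ell\theta^2=o(\sqrt s),\qquad\int^s\frac{T^2}X\lesssim\log s.\tag{4.11}$$
As $|a|^2\sim X$, this is the rate stated for the expanding regime. It remains to identify $\kappa$ and the constant.

### 4.3. Selection of an eigenvector

Put $\hat a=a/|a|$ and $\rho=X/(8\pi|a|^2)$. By (4.1), $\rho\to\kappa$. Define
$$g=\max_j|\hat a_j|\,\big|(M(p)\hat a-\rho\hat a)_j\big|.$$

**Lemma 4.2 (Eigenvector equation).** *We have $g\to0$ and $\int^sg^2=o(\sqrt s)$.*

*Proof.* **Step 1.** Variation of $a$.

Let $s<s'\le s+\ell(s)$. By (4.3) and (4.4), $X(s')\sim X(s)$. By (4.10), $|p(s')-p(s)|\lesssim\sqrt X\,\ell$. Remove the discs of radius $X^{1/4}$ about the points $p_j(s)$. On the remaining region, (3.1) gives
$$U(s')-U(s)=2\sum_j(a_j(s')-a_j(s))G_j+O(X^{2/3})\quad\text{in }L^2(m\,dz).$$
On this region $\|G_j\|^2\sim\ell$, while the cross products are $O(1)$. By (3.3),
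$$\sqrt\ell\,|a(s')-a(s)|\lesssim T(s)+T(s')+\int_s^{s'}\sqrt K+X^{2/3}.\tag{4.12}$$

**Step 2.** A localized Pohozaev identity.

Fix a unit interval $\mathcal I$ and a time $s\in\mathcal I$. Put $\zeta=\chi_j(z)(z-p_j(s))$ and $P=\int m\zeta\,u_s\cdot\partial_zu$. Multiplying (1.3) by $\zeta\,\partial_zu$ gives
$$P'+P=-2\int\partial_{\bar z}\zeta\;\partial_zu\cdot\partial_zu+O(K).\tag{4.13}$$
The integral is supported in $\mathcal O$. Replace $u$ there by $2w$, with the parameters of time $s$. The product $\partial_zu\cdot\partial_zu$ becomes the meromorphic function $4\,\partial_zw\,\partial_z\bar w$.

Suppose that $\sigma_j=1$; the other case is conjugate. The function $\partial_zw$ has principal part $-b_j(z-p_j)^{-2}$ at $p_j$. The definition of $M$ gives
$$(1-|p_j|^2)\,\partial_{\bar z}w(p_j)=-(Ma)_j.$$
By the residue theorem, (3.1) and (3.3), at any time $s'\in\mathcal I$ the right side of (4.13) equals
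$$8\pi\,a_j\overline{(Ma)_j}\,(s)+O\Big(K(s')+\sqrt X\big(T(s')+|a(s')-a(s)|+X^{3/4}\big)\Big).$$

Next, $Z\cdot\partial_zu=\partial_z(1-u_3)$, and $\|\zeta\nabla u\|_2\lesssim\sqrt{X\ell}$ by (3.2) and (4.10). Substituting $u_s=h-\beta Z$, and using (3.7) and (4.1), we find at time $s'$
$$\begin{aligned}P&=\beta\int\partial_z(m\zeta)(1-u_3)+O(X\theta\sqrt\ell)\\&=X|\hat a_j|^2+O\big(X/\ell+T\sqrt X+X\theta\sqrt\ell\big).\end{aligned}$$

Integrate (4.13) against a fixed bump function on $\mathcal I$ with integral one. In the term $P'$, move the derivative onto the bump function. Use (4.12) and $K/X\lesssim\ell^{-1}+\theta^2$ to compare the values at $s'$ with those at $s$. This gives
$$g(s)\lesssim\ell^{-1}+\frac{T(s)}{\sqrt X}+\int_{\mathcal I}\Big(\frac T{\sqrt X}+\sqrt\ell\,\theta\Big).$$
Squaring and using (4.7),
$$\int_{\mathcal I}g^2\lesssim\int_{\mathcal I}(\ell^{-2}+\ell\theta^2).$$
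By (4.11), $\int^sg^2=o(\sqrt s)$ and $\int^\infty g^2/\ell<\infty$.

**Step 3.** Convergence.

Fix $\varepsilon\in(0,1)$. On the window $[s,s+\varepsilon\ell(s)]$ we have $\int K/X\lesssim\varepsilon+o(1)$. By (4.12) and Cauchy–Schwarz, $\hat a$ oscillates there by $O(\varepsilon)+o(1)$, and so does $g$. The mean of $g^2$ over the window tends to zero, by Step 2. Hence $\limsup g\lesssim\varepsilon$. ∎

Every limit point $v$ of $\hat a$ therefore satisfies
$$v_j\,(M(p^\infty)v-\kappa v)_j=0\quad\text{for all }j.$$
So $\kappa$ is an eigenvalue of the principal submatrix indexed by the support of $v$. If the ratios $\lambda_j/\lambda_k$ are bounded, this support is full, and $\kappa$ is an eigenvalue of $M(p^\infty)$.

### 4.4. The constant

Assume that the ratios are bounded and that $\kappa$ is simple, with unit eigenvector $v$. Then $|M(p)\hat a-\rho\hat a|\lesssim g$. The spectral gap gives $\operatorname{dist}(\hat a,\mathbb Cv)\lesssim g+X^{1/4}$, and hence
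$$|\hat a_j|\to|v_j|,\qquad\hat a^*M(p)\hat a=\kappa+O(g^2+X^{1/4}).\tag{4.14}$$

Define the large smooth function $\Lambda(s)$ by $I=8\pi e^{-\Lambda}(\Lambda+c_*)$. By (3.5),
$$|a|^2e^\Lambda=1+o(\ell^{-1})+O\Big(\frac T{\sqrt{X\ell}}\Big).\tag{4.15}$$
In particular, $\Lambda=\ell+O(1)$ and $Xe^\Lambda/8\pi\to\kappa$.

Put $L=\Lambda+c_*-1$, so that $I'e^\Lambda/8\pi=-LL'$. Multiplying (4.2) by $e^\Lambda/8\pi$ gives
$$LL'+(LL')'-LL'^2=\frac{e^\Lambda}{8\pi}\big(2(E-4\pi N)-K-r\big).\tag{4.16}$$
We integrate each term up to time $s$, with error $o(\sqrt s)$.

- The term $(LL')'$ contributes $O(\sqrt\ell)$, since $|L'|\lesssim\ell^{-1/2}$.
- By (4.4), $LL'^2=4\mu^2/\ell+O(\ell^{-2}+\theta\ell^{-1/2}+\theta^2)$. By (4.11), its integral is $4\kappa^{3/2}\sqrt s+o(\sqrt s)$.
- We have $Ke^\Lambda/8\pi=(\kappa+o(1))\ell'$. Its integral is $2\kappa^{3/2}\sqrt s+o(\sqrt s)$.
- By (4.6) and (4.11), the integral of $|r|e^\Lambda$ is $O(\log s)$.
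- By (3.4), (4.14) and (4.15),
$$\frac{e^\Lambda}{8\pi}(E-4\pi N)=\kappa+o(\ell^{-1})+O\Big(g^2+\frac{T^2}X+\frac T{\sqrt{X\ell}}\Big).$$
By Lemma 4.2, (4.11) and Cauchy–Schwarz, its integral is $\kappa s+o(\sqrt s)$.

Altogether,
$$\tfrac12L^2=2\kappa s+2\kappa^{3/2}\sqrt s+o(\sqrt s),\qquad\text{so}\qquad L=2\sqrt{\kappa s}+\kappa+o(1).$$
By (4.15), $|a|=e^{(c_*-1-\kappa)/2}e^{-\sqrt{\kappa s}}(1+o(1))$. With (4.14) and $\lambda_j=2|a_j|\tau$, this is (1.6). Theorem 1.2 is proved. ∎

## 5. Stability and the one-soliton classification

### 5.1. Proof of Theorem 1.3

Let $q$ be regular. Let $\kappa_1$ be the least eigenvalue of $M(q)$ and $v$ its unit eigenvector. Fix $\varepsilon_0\in(0,1)$ so that no other eigenvalue lies below $\kappa_1+4\varepsilon_0$. We also require that unit vectors $y$ with $y^*M(q)y\le\kappa_1+3\varepsilon_0$ have all entries bounded away from zero. Take $\mu_0>\kappa_1+1$.

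**Step 1.** A sufficient condition.

Suppose that at some time $s_0$,
$$(u,u_s)\text{ is }\delta_1\text{-close to }q\quad\text{and}\quad\mu<\kappa_1+\varepsilon_0.\tag{5.1}$$
By Section 4.2 and Proposition 4.1, the solution stays $\delta$-close, with $\mu\le\kappa_1+2\varepsilon_0$, as long as it exists. By (3.4) and (4.1), $\hat a^*M(q)\hat a\le\kappa_1+3\varepsilon_0$. Hence $|a_j|\sim\sqrt X$ for every $j$.

Suppose that the maximal time $s_1$ is finite. Since $\ell'\le2$, all $|a_j|$ are bounded below on $[s_0,s_1)$. By (3.2), every hyperbolic ball of some fixed radius then carries energy $O(\delta)$, uniformly in $s<s_1$.

Take a point of the hyperboloid $s=s_1$, and move it to $(t_1,0)$ by a Lorentz transformation. For small $\varepsilon$, the disc $\{t=t_1-\varepsilon,\ |x|\le2\varepsilon\}$ lies below this hyperboloid. It also lies in the domain of dependence of a ball of radius $O(\varepsilon)$ on an earlier hyperboloid. So its energy is $O(\delta)$. Extend the data from this disc to the plane with energy $O(\delta)$. By (S) and finite speed of propagation, the solution continues smoothly past the point. By compactness of the support, this contradicts the maximality of $s_1$.

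The solution is thus global and in the expanding regime, with bounded ratios. For $\delta_1$ small, $p^\infty$ is close to $q$, hence regular. Moreover $\kappa\le\kappa_1+2\varepsilon_0$, so $\kappa$ is the least eigenvalue of $M(p^\infty)$, and (1.6) holds.

**Step 2.** Openness.

Take a solution in the set of Theorem 1.3, and let $q=p^\infty$. By Section 4, $\mu\to\kappa_1$, so (5.1) holds at some large $s_0$. Condition (5.1) is open in $H^1\times L^2$. It involves only a compact region of spacetime, since the supports are controlled. By continuous dependence it holds for nearby data, and Step 1 applies to them.

**Step 3.** Existence.

Form $w_0=\sum v_jG_j$ with $p=q$. Choose $\chi\in C_c^\infty(\mathbb D)$, equal to one on each $D_j(5r_0)$, such that $\varepsilon_1=\|\nabla((1-\chi)w_0)\|_2$ is as small as we wish. At $s=0$ prescribe
$$u=\Pi(\varepsilon\chi w_0),\qquad u_s=0.$$
As $\varepsilon\to0$ with $\chi$ fixed, these data are $\delta_1$-close to $q$, with $\mathcal D\sim\varepsilon$. Also (3.9) holds with $a=\varepsilon v$, $p=q$ and $R_j=\mathrm{Id}$.

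For a harmonic function $w$, the tension of $\Pi(w)$ has modulus $16|w||w_z||w_{\bar z}|(1+|w|^2)^{-2}$. At distance $\varrho$ from $q_j$ this is $O(\varepsilon^3\varrho(\varrho^2+\varepsilon^2)^{-2})$, which is $O(\varepsilon^{3/2})$ in $L^{4/3}$. Away from the poles, $\operatorname{div}J=2\varepsilon\,\mathbf n\times\Delta(\chi w_0)+O(\varepsilon^2)$. Hence $T\lesssim\varepsilon_1\varepsilon+o(\varepsilon)$, and (3.4) gives
$$X=8\pi\varepsilon^2\big(v^*M(q)v+O(\varepsilon_1^2)+o(1)\big).\tag{5.2}$$
By (4.1), condition (5.1) holds when $\varepsilon_1$ and then $\varepsilon$ are small. The solution is global for $s\geq0$, and $p^\infty\to q$ as $\varepsilon\to0$.

The data on the hyperboloid $s=0$ are constant for $t\ge t_2$, for some $t_2$. Extending the solution by $\mathbf n$ gives a smooth wave map on $\{t\ge t_2\}$, whose data at $t_2$ are constant outside a compact subset of $\{|x|<t_2\}$. Scaling turns them into localized data at $t=1$, and does not affect (1.6). This proves Theorem 1.3. ∎

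Formula (5.2) holds for any configuration and any unit vector $v$ without zero entries. If $M(q)$ has a negative eigenvalue, we can therefore make $X<0$. Since $\mathcal E$ is nonincreasing, this proves the last assertion of Remark 1.5.

### 5.2. Proof of Theorem 1.1

Let $E_0<12\pi$ be the conserved energy. Let $d$ be the hyperbolic distance from the origin. The energy flux through a hyperboloid gives
$$E_0=\int m\Big(\tfrac12\cosh d\,\big(|u_s|^2+m^{-1}|\nabla u|^2\big)-\sinh d\;u_s\cdot\partial_du\Big)\ge E-\tfrac12K.\tag{5.3}$$
The inequality holds because $(\cosh d-1)(\cosh d+1)=\sinh^2d$.

Since $K$ is integrable, so is $T^2$, by Proposition 2.1. Choose $s_n\to\infty$ along which $K+T\to0$. Then $E(u(s_n))\to\lim\mathcal E<12\pi$. We claim that this limit is $4\pi$.

**Step 1.** Weak limits are trivial.

Compose $u(s_n)$ with arbitrary isometries of the hyperbolic plane. Any weak limit lies in $\mathbf n+H^1_0$ and satisfies $\operatorname{div}(u\times\nabla u)=0$. It is weakly harmonic, hence equal to $\mathbf n$ by (L). By Rellich's theorem,
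$$\epsilon_n:=\sup_{\mathcal B}\|\mathbf 1_{\mathcal B}(u(s_n)-\mathbf n)\|\to0,$$
where $\mathcal B$ ranges over hyperbolic balls of radius one.

**Step 2.** The energy gap.

At time $s_n$, decompose $B=\nabla\alpha+\nabla^\perp\xi+\nabla^\perp\eta$ on $\mathbb D$, with $\alpha,\xi\in H_0^1$ and $\eta$ harmonic. Then $\|\nabla\alpha\|_2=T\to0$. Integrating by parts,
$$\|\nabla\eta\|_2^2=\int\big((u-\mathbf n)\times\nabla u\big)\cdot\nabla^\perp\eta\lesssim\big\|\,|u-\mathbf n|\,\nabla\eta\big\|_2\lesssim\epsilon_n\|\nabla\eta\|_2.$$
The last step uses the mean value property of $\nabla\eta$ on a cover by unit balls. Thus $B=\nabla^\perp\xi+o(1)$ in $L^2$. Since the degree is one,
$$\|\nabla\xi\|_2^2\to y:=4(\lim\mathcal E-4\pi)<32\pi.$$

By (W) and $\Delta\xi=\Delta u+\Omega$, the functions $\xi$ are uniformly bounded. By (1.7),
$$\Delta\xi=-u\times\operatorname{div}J+B_1\times B_2.$$
Test this with $\xi$. The first term contributes $O(T\|\nabla(u\times\xi)\|_2)=o(1)$. The second contributes $\int\xi\cdot(\partial_1\xi\times\partial_2\xi)+o(1)$. By (W), $y\le(32\pi)^{-1/2}y^{3/2}$. Hence $y=0$, which proves the claim.

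**Step 3.** Conclusion.

Extend $u(s_n)$ by $\mathbf n$ and apply (R). The resulting harmonic map has energy $o(1)$ outside $\mathbb D$, so its centre $p$ lies in $\mathbb D$ and $|b|=o(1-|p|)$. Move $p$ to the origin by an isometry, which preserves (1.3). For large $n$, the solution is then $\delta_1$-close to the configuration $q=0$, $\sigma=1$.

Section 4 now applies with $M=(1)$. Here $\kappa=1$ and $c_*=0$, so (1.6) is (1.4). Openness follows from Theorem 1.3. By the equality in (5.3), the data of Section 5.1 with $q=0$ have energy tending to $4\pi$ as $\varepsilon\to0$. So the open set is nonempty. ∎

## Appendix A. A spectral inequality

**Lemma A.1.** *Let $\omega:\mathbb R^2\to\mathbb S^2$ be a harmonic map of degree one. For compactly supported $\xi\in H^1(\mathbb R^2;\mathbb R^3)$,*
$$-\mathcal V(\omega,\xi,\xi)\le\tfrac12\|\nabla\xi\|_2^2.$$

*Proof.* By conformal invariance, we may work on $\mathbb S^2$ with $\omega(x)=x$. Let $L_i=(x\times\nabla)_i$, and let $S_i\xi=e_i\times\xi$ for the standard basis $e_i$. By the symmetry of $\mathcal V$,
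$$-\mathcal V(x,\xi,\xi)=\int\xi\cdot\sum_iS_iL_i\xi.$$
The operators $L_i-S_i$ generate the rotations of vector fields. On fields whose components are spherical harmonics of degree $k\geq1$, their Casimir operator has the eigenvalues $-n(n+1)$ with $n\in\{k-1,k,k+1\}$. Since $\sum L_i^2=-k(k+1)$ and $\sum S_i^2=-2$, the eigenvalues of $\sum S_iL_i$ are $-k-1$, $-1$ and $k$. Each is at most $\frac12k(k+1)$. Constants contribute nothing. ∎

This spectrum also appears in the stability theory of conformal maps of the sphere [21]; see [26] for the rigidity problem in higher degree.
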